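\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Step}[1]{\medskip\noindent{\em #1}\smallskip\par\noindent}
\newtheorem{theorem}{Theorem}
\newtheorem{coro}{Corollary}[section]
\newtheorem{lem}[coro]{Lemma}
\newtheorem{prop}[coro]{Proposition}
\newtheorem{definition}[coro]{Definition}

\begin{document}

\title{\bf Crystalline order in the three-dimensional Ohta-Kawasaki model at the onset of microphase separation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study global minimizers of the three-dimensional Ohta-Kawasaki energy on very large tori, in the limit where the parameters approach the critical point. No periodicity, symmetry or mode truncation is assumed. The minimizers converge to stationary solutions of the Helmholtz equation that minimize a quartic energy. We prove that every nontrivial ground state of this limit problem has Bragg peaks. In the whole range between the order-disorder transition and the spinodal we prove that it is a three-dimensional crystal: it is almost periodic, and its wave vectors span $\R^3$. The transition is discontinuous. The main ingredient is a theorem of Szemer\'edi-Trotter type, which says that an ergodic Helmholtz field in $\R^3$ with continuous spectrum has zero third moment. We identify the crystal as body-centered cubic only under a sign condition on its phases, and we do not prove periodicity before the limit is taken.
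\end{abstract}

\section{Introduction}

Competition between short-range attraction and Coulomb repulsion is a basic mechanism of pattern formation. Its standard model is the energy introduced by Ohta and Kawasaki \cite{OK} for diblock copolymer melts,
\begin{equation}\label{EE}
\mathcal E[u]=\int_\Omega\Big(\frac{\eps^2}{2}|\nabla u|^2+W(u)+\frac12(u-\bar u)(-\Delta)^{-1}(u-\bar u)\Big)dx,
\end{equation}
where $W(u)=\frac14(1-u^2)^2$, the domain $\Omega$ is a flat torus, and $u\in H^1(\Omega)$ has prescribed mean $\bar u$. The central conjecture about \eqref{EE} is that in large domains its minimizers are crystalline, although the energy is invariant under translations and, in the bulk, under rotations.

For thin interfaces in one dimension, periodicity goes back to M\"uller \cite{Mu}. In higher dimensions Alberti, Choksi and Otto \cite{ACO} proved that the energy of sharp interface minimizers is uniformly distributed. Goldman, Muratov and Serfaty \cite{GMS1}, whose paper is our starting point, analyzed the onset of the droplet phase in two dimensions. They found round droplets of equal size and uniform density, and in \cite{GMS2} they reduced the arrangement of the droplets to the renormalized energy of \cite{SS}. Optimality of the triangular lattice for that energy has now been announced in \cite{OAI,MS}, and global minimality of lamellae has been obtained by Reggiani \cite{Reg}.

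Much less is known about patterns that are ordered in three directions. At low density the problem reduces to the liquid drop model \cite{CP,KMN}, whose minimizers were recently identified \cite{CG}. The body-centered cubic (bcc) arrangement of point charges is optimal among Bravais lattices \cite{MN}, and stationary states with prescribed space groups have been constructed by validated computation \cite{BW}. These results do not say whether a global minimizer of \eqref{EE} has positional order.

We address this question near the critical point $(\eps,\bar u)=(\frac12,0)$. There the order parameter is a small superposition of plane waves whose wave vectors lie on a sphere. According to the theory of Landau \cite{La}, Alexander and McTague \cite{AM} and Leibler \cite{Le}, the cubic term in the energy rewards triples of wave vectors that sum to zero, and this produces a first order transition to a bcc crystal. The prediction comes from comparing a short list of candidates, and such a list can be incomplete: an orthorhombic network phase was added to Leibler's diagram much later \cite{RM}. More seriously, the theory assumes from the start that the spectrum is discrete. A sphere of wave vectors also carries many disordered fields with continuous spectrum, so that one has to exclude ``turbulent'' ground states in the sense of Ruelle \cite{Ru}.

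The purpose of this paper is to derive discreteness of the spectrum from energy minimization. We first pass to a variational problem for stationary solutions of $\Delta v+v=0$. We then show that all its nontrivial ground states have Bragg peaks. From the ordering transition up to the spinodal, we show that there is no diffuse scattering at all and that the peaks span $\R^3$. In that range the ground states are therefore three-dimensional crystals in the crystallographers' sense. We know of no earlier proof of such a statement in this regime.

The proof has two parts. The first is a statement in incidence geometry. A finite set of $N$ points on the sphere contains $O(N^{4/3})$ triples with zero sum \cite{ST,CEGSW}, whereas $N^{3/2}$ would be needed to produce a third moment of order one with equal amplitudes. We prove a counterpart of this fact for arbitrary atomless spectral measures. It combines polynomial partitioning \cite{GK}, used as in \cite{KMS}, with the mean ergodic theorem and a biorthogonality argument in the tradition of Zygmund \cite{Zy}. Incidence bounds were applied to moments of toral eigenfunctions in \cite{BB,BD}. In the second part we show that whatever continuous component remains can be replaced by two or three plane waves at a strictly lower energy.

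Our results fall short of the full conjecture in three respects. They concern the limit at the critical point, as those of \cite{GMS1} concern a sharp interface limit. They give almost periodicity rather than periodicity. Finally, they single out the bcc lattice only among states with unfrustrated phases.

The results are stated in Sec.~\ref{s:res}, and Sec.~\ref{s:aux} collects the tools. Theorems \ref{t:lim}--\ref{t:bcc} are proved in Secs.~\ref{s:lim}--\ref{s:bcc}, in that order.

\paragraph{Some notations.} We write $S^2$ for the unit sphere of $\R^3$, $D=-i\nabla$, and $t_+=\max(t,0)$. For $k\ne0$ we set
\[
C_k:=\{p\in S^2:\ |p-k|=1\}.
\]
For $0<|k|<2$ this is a circle with center $k/2$, and for $|k|\ge2$ it has at most one point. Two such sets with different $k$ have at most two common points, and $C_{-k}=-C_k=C_k-k$ is disjoint from $C_k$.

\section{Statement of results}\label{s:res}

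Fix $\tau\in\R$. For small $\delta>0$ let $\Omega$ be the cubic three-dimensional torus of side $\ell=\ell_\delta$, and let
\begin{equation}\label{scal}
\bar u=-\tfrac13\delta,\qquad \eps=\tfrac12\big(1-\tfrac13\delta^2-\tau\delta^2\big),\qquad \delta\ell_\delta\to\infty\ \text{ as }\delta\to0 .
\end{equation}
The size of the torus is otherwise arbitrary, and positive $\bar u$ is covered by the symmetry $u\to-u$. Write $u(x)=\bar u+\delta v(x/\sqrt\eps)$, so that $v$ has zero mean on the torus $\mathbb T_L$ of side $L=\ell/\sqrt\eps$. Expanding $W$ gives $\mathcal E[u]=\ell^3\big(W(\bar u)+\delta^4F^\delta[v]\big)$, where
\begin{equation}\label{Fd}
F^\delta[v]:=\frac1{L^3}\int_{\mathbb T_L}\Big(\frac{\eps}{2\delta^2}|\Lambda v|^2+w(v)\Big)dx,\qquad w(t):=-\frac\tau2t^2-\frac13t^3+\frac14t^4,
\end{equation}
and $\Lambda:=|D|-|D|^{-1}$. The uniform state loses linear stability at the spinodal $\tau=0$.

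\subsection{The limit problem}

As in \cite{SS}, we describe a configuration by what is seen from a random point. Let $P_v$ be the law on $L^2_{\rm loc}(\R^3)$ of $v(x+\cdot)$, with $x$ uniformly distributed in $\mathbb T_L$. Let $\mathcal P$ be the set of translation invariant probability measures $P$ on $L^2_{\rm loc}(\R^3)$ that are concentrated on real solutions of
\[
\Delta v+v=0\quad\text{in }\R^3
\]
and satisfy $\av{v^4}<\infty$. Here $\av{\cdot}$ is the expectation under $P$, and fields are evaluated at the origin unless an argument is shown. We set
\[
F^0[P]:=\av{w(v)},\qquad F_*:=\inf_{\mathcal P}F^0 .
\]

\begin{theorem}\label{t:lim} {\bf(Variational limit)} Assume \eqref{scal}.
\begin{itemize}
\item[i)] (Lower bound) If $\limsup F^\delta[v_\delta]<\infty$, then along a subsequence $P_{v_\delta}\rightharpoonup P\in\mathcal P$, and $\liminf F^\delta[v_\delta]\ge F^0[P]$ along that subsequence.
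\item[ii)] (Upper bound) For every ergodic $P\in\mathcal P$ there are $v_\delta$ of zero mean such that $P_{v_\delta}\rightharpoonup P$ and $F^\delta[v_\delta]\to F^0[P]$.
\end{itemize}
\end{theorem}

\begin{definition}
A {\em ground state} is an ergodic $P\in\mathcal P$ with $F^0[P]=F_*$. It is {\em trivial} if $v=0$ almost surely.
\end{definition}

Since $F^0$ is affine, Theorem \ref{t:lim} and the ergodic decomposition show that $\min F^\delta\to F_*$. They also show that if $F^\delta[v_\delta]-\min F^\delta\to0$, then almost every ergodic component of every limit of $P_{v_\delta}$ is a ground state. In particular, ground states exist.

\subsection{Crystalline order}

The {\em diffraction measure} of an ergodic $P\in\mathcal P$ is the even measure $\rho$ on $S^2$ defined by
\[
\av{v(0)v(x)}=\int_{S^2}e^{ip\cdot x}d\rho(p).
\]
Its atoms are the Bragg peaks. If $\rho$ is purely atomic, then almost every realization is almost periodic in the sense of Besicovitch:
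\[
v(x)=\sum_p\hat v(p)e^{ip\cdot x},\qquad |\hat v(p)|^2=\rho(\{p\}).
\]
Every finite even measure on $S^2$ without atoms is the diffraction measure of some ergodic $P\in\mathcal P$, for instance a Gaussian one. Such fields cannot profit from the cubic term.

\begin{theorem}\label{t:cub}
There is a universal constant $C_0$ such that $|\av{v^3}|\le C_0\av{v^2}^{3/2}$ for every ergodic $P\in\mathcal P$. If $\rho$ has no atoms, then $\av{v^3}=0$.
\end{theorem}

The following is our main result.

\begin{theorem}\label{t:main} {\bf(Crystallization)}
There is $\tau_c\in[-\frac{16}{81},-\frac{32}{405}]$ such that the trivial state is the only ground state for $\tau<\tau_c$ and is not a ground state for $\tau>\tau_c$. Let $P$ be a nontrivial ground state.
\begin{itemize}
\item[i)] For every $\tau$, the measure $\rho$ has atoms.
\item[ii)] If $\tau\le0$, then $\rho$ is purely atomic and its atoms span $\R^3$.
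\item[iii)] If $\tau<0$, then $\av{v^2}^{1/2}\ge 3|\tau|/(2C_0)$. Thus the amplitude jumps at $\tau_c$.
\end{itemize}
\end{theorem}

Part ii) excludes lamellae, cylinders and every state with a disordered component. It has the following meaning for the original energy. Let $\mathcal T_J$ be the set of linear combinations of at most $J$ plane waves with wave vectors in $S^2$, and put
\[
d_{J,R}(v):=\inf_{\phi\in\mathcal T_J}\frac1{|B_R|}\int_{B_R}|v-\phi|^2dx .
\]

\begin{coro}\label{c:fin}
Let $\tau_c<\tau\le0$ and $F^\delta[v_\delta]-\min F^\delta\to0$. Then, along a subsequence,
\[
\lim_{J\to\infty}\ \sup_{R>0}\ \lim_{\delta\to0}\ \frac1{L^3}\int_{\mathbb T_L}d_{J,R}\big(v_\delta(x+\cdot)\big)dx=0 .
\]
\end{coro}

So the number of waves needed to describe a minimizer in a typical window does not depend on the size of the window. For a general solution of the Helmholtz equation this number grows like $R^2$.

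We finally turn to the predicted lattice. Let $\mathcal R$ consist of the twelve vectors obtained from $(\pm1,\pm1,0)/\sqrt2$ by permuting coordinates. The function $v_{\rm bcc}(x):=\sum_{p\in\mathcal R}e^{ip\cdot x}$ has a bcc lattice of periods, and a random translate of it defines an ergodic element of $\mathcal P$ with
\begin{equation}\label{bccm}
\av{v_{\rm bcc}^2}=12,\qquad\av{v_{\rm bcc}^3}=48,\qquad\av{v_{\rm bcc}^4}=540 .
\end{equation}
We call an ergodic state with purely atomic $\rho$ {\em unfrustrated} if $\hat v(p_1)\hat v(p_2)\hat v(p_3)\hat v(p_4)\ge0$ whenever $p_1+\dots+p_4=0$. This includes all series with nonnegative coefficients, periodic or not.

\begin{theorem}\label{t:bcc}
Let $-\frac{32}{1089}\le\tau\le0$ and $A:=\frac1{45}(2+\sqrt{4+45\tau})$. Up to rotations, the unique minimizer of $F^0$ among unfrustrated states is the random translate of $Av_{\rm bcc}$.
\end{theorem}

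In this range, therefore, a ground state other than bcc would have to be an almost periodic crystal with frustrated phases. Theorems \ref{t:cub}--\ref{t:bcc} concern only $F^0$, which is also the weak crystallization energy associated with the Swift-Hohenberg and Landau-Brazovskii models.

\section{Some auxiliary lemmas}\label{s:aux}

Throughout this section $P\in\mathcal P$ is ergodic. We identify a complex random variable $f$ with the stationary field $f(x)$ obtained by translating the sample. We write $(f,g)=\av{f\bar g}$ and $\|f\|^2=(f,f)$. The translations form a unitary group on $L^2(P)$, so that $f(x)=\int e^{ik\cdot x}d\Pi(k)f$ for a projection valued measure $\Pi$ on $\R^3$. Put
\[
\rho_f(E):=\|\Pi(E)f\|^2,\qquad \spec f:=\operatorname{supp}\rho_f,\qquad \hat f(k):=\Pi(\{k\})f .
\]
Thus $\rho=\rho_v$. We use the following standard facts.

\begin{itemize}
\item[(S1)] For $m\in C_c^\infty(\R^3)$ the operator $m(D)$ is an average of translations against an integrable kernel, so it is bounded on $L^4(P)$. If $f,g\in L^4$ have compact spectra, then $\spec(fg)\subset\spec f+\spec g$ and $\spec\bar f=-\spec f$.
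\item[(S2)] (Mean ergodic theorem) If $\chi$ is the Fourier transform of an integrable function and $\chi(0)=1$, then $\chi((D-k)/t)f\to\hat f(k)$ as $t\to0$. The convergence is in $L^2$ for $f\in L^2$ and in $L^4$ for $f\in L^4$. Moreover $\hat f(0)=\av f$.
\item[(S3)] Each $\hat f(k)$ is an eigenfunction of the translations, with frequency $k$ and constant modulus, and each eigenspace is one-dimensional. The eigenfunctions span $L^2(\mathcal K)$, where the Kronecker factor $\mathcal K$ is a rotation on a compact abelian group.
\end{itemize}

We decompose
\begin{equation}\label{dec}
v=a+c,\qquad a:=\mathbb E[v\,|\,\mathcal K]=\sum_p\hat v(p).
\end{equation}
Both $a$ and $c$ are real, belong to $L^4$, and have spectrum in $S^2$. The measures $\rho_a$ and $\rho_c$ are the atomic and the atomless parts of $\rho$. By Fej\'er summation on the compact group, $a$ is an $L^4$ limit of finite sums of eigenfunctions with frequencies in $S^2$.

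\begin{lem}\label{l:four}
Let $f\in L^4$ be real with $\spec f\subset S^2$. Then
\begin{equation}\label{four}
\av{f^4}\ge\tfrac32\|f\|^4+\tfrac98\|\Pi(S^2)f^2\|^2 .
\end{equation}
If $f\ne0$ and $\av{f^4}=\frac32\|f\|^4$, then $\rho_f$ has atoms.
\end{lem}

\begin{proof}
By (S1) all derivatives of $f$ are in $L^4$. Stationarity gives $\av{\operatorname{div}(f^3\nabla f)}=0$, that is, $3\av{f^2|\nabla f|^2}=\av{f^4}$. Hence $\int|k|^2d\rho_{f^2}=\frac43\av{f^4}$, and
\[
\av{f^4}=\tfrac38\int(4-|k|^2)\,d\rho_{f^2}(k).
\]
The measure $\rho_{f^2}$ lives on $\{|k|\le2\}$ and has mass $\|f\|^4$ at the origin. This proves \eqref{four}.

If $\av{f^4}=\frac32\|f\|^4$, then $(\Delta+4)(f^2-\|f\|^2)=0$, which reads $|\nabla f|^2+f^2=2\|f\|^2$. Taking the gradient and the Laplacian gives $\nabla^2f\,\nabla f=-f\nabla f$ and $|\nabla^2f|^2=f^2$. Where $\nabla f\ne0$ we therefore have $\nabla^2f=-f\,n\otimes n$ with $n=\nabla f/|\nabla f|$, so $n$ is locally constant. By analyticity each realization is a single cosine wave. Its wave vectors $\pm p$ are deterministic by ergodicity.
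\end{proof}

Fix $0\le\chi\in C_c^\infty(B_2)$ with $\sum_{\alpha\in\Z^3}\chi(\cdot-\alpha)=1$. For $t>0$ put $\chi_\alpha(p):=\chi(p/t-\alpha)$ and $f^\alpha:=\chi_\alpha(D)f$.

\begin{lem}\label{l:sq}
There is a universal $C$ such that for every $f\in L^4$
\[
\limsup_{t\to0}\Big\langle\Big(\sum_\alpha|f^\alpha|^2\Big)^2\Big\rangle\le C\|f\|^4 .
\]
\end{lem}

\begin{proof}
We have $f^\alpha=\int\check\chi(y)e^{i\alpha\cdot y}f(-y/t)\,dy$. Up to a constant, these are the Fourier coefficients of the $2\pi$-periodization of $y\mapsto\check\chi(y)f(-y/t)$. The Parseval identity and the Cauchy-Schwarz inequality give
\[
\sum_\alpha|f^\alpha|^2\le C\int|\check\chi(y)|\,|f(-y/t)|^2dy .
\]
By (S2) the right-hand side converges in $L^2$ to a universal multiple of $\|f\|^2$.
\end{proof}

The next lemma controls the Bragg peaks of a square.

\begin{lem}\label{l:circ}
Let $f\in L^4$ be real with $\spec f\subset S^2$. For $k\ne0$ we have
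\begin{equation}\label{circ1}
|\widehat{f^2}(k)|\le\rho_f(C_k)\le\tfrac12\|f\|^2 .
\end{equation}
If $\rho_f$ has no atoms, then in addition
\begin{equation}\label{circ2}
\sum_{k\ne0}|\widehat{f^2}(k)|\le\|f\|^2,\qquad\text{and}\qquad 18\,|\widehat{f^2}(k)|^2\le\av{f^4}\quad\text{if }|k|=1 .
\end{equation}
\end{lem}

\begin{proof}
Let $\omega$ be a unimodular eigenfunction with frequency $k$; if there is none, then $\widehat{f^2}(k)=0$. Put $z:=\Pi(C_k)f$, so that $\bar z=\Pi(C_{-k})f$. The spectra of $\bar\omega f$ and $f$ meet only in $C_{-k}$. Hence
\begin{equation}\label{fz}
\av{\bar\omega f^2}=(\bar\omega f,f)=(\bar\omega z,\bar z)=\av{\bar\omega z^2},
\end{equation}
and \eqref{circ1} follows. If $\rho_f$ has no atoms, the sets $C_k$ are disjoint up to null sets, which gives the first part of \eqref{circ2}.

Now let $|k|=1$, so that $C_{\pm k}=S^2\cap\{p\cdot k=\pm\frac12\}$. The averages $M^{-1}\sum_{j=1}^M(-1)^jf(2\pi jk)$ converge in $L^2$ to $z+\bar z$. Thus $\av{(z+\bar z)^4}\le\av{f^4}$, and $z\in L^4$ by (S1). Since $\av{z^4}=\av{z^3\bar z}=0$ by (S1), we get $6\av{|z|^4}\le\av{f^4}$. In view of \eqref{circ1} and \eqref{fz}, it remains to prove
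\begin{equation}\label{wick}
\av{|z|^4}=2\|z\|^4+|\widehat{z^2}(k)|^2 .
\end{equation}

Let $T$ be the distribution on $\R^{12}$ determined by
\[
T\big(e^{i(p_1\cdot y_1+p_2\cdot y_2-p_3\cdot y_3-p_4\cdot y_4)}\big)=\av{z(y_1)z(y_2)\bar z(y_3)\bar z(y_4)} .
\]
It is supported in the compact set where all $p_j\in C_k$ and $p_1+p_2=p_3+p_4$. A chord of a circle that is not a diameter is determined by its midpoint. So at every point of the support, $p_1=p_3$ or $p_1=p_4$ or $p_1+p_2=k$. Take $\varphi\in C_c^\infty(\R^3)$ equal to $1$ near the origin, and set
\[
\varphi_1=\varphi\Big(\frac{p_1-p_3}{t_1}\Big),\qquad\varphi_2=\varphi\Big(\frac{p_1-p_4}{t_2}\Big),\qquad\varphi_3=\varphi\Big(\frac{p_1+p_2-k}{t_3}\Big).
\]
Then $T\big((1-\varphi_1)(1-\varphi_2)(1-\varphi_3)\big)=0$. For smooth $\Phi$ we have
\[
\lim_{t_1\to0}T(\Phi\varphi_1)=\iint\Phi(p,q,p,q)\,d\rho_z(p)\,d\rho_z(q),
\]
and the same holds for $\varphi_2$ with $\Phi(p,q,q,p)$. Indeed, for exponentials $\Phi$ this is (S2) applied to $z(y_1)\bar z(y_3)$, and the general case follows by Fourier inversion and dominated convergence. Also $T(\varphi_3)\to|\widehat{z^2}(k)|^2$ as $t_3\to0$.

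Expand the product, and let $t_1$, $t_2$, $t_3$ tend to zero in this order. The terms with two or more factors $\varphi_j$ are bounded in the limit by a multiple of the $\rho_z\otimes\rho_z$ measure of $\{p=q\}\cup\{p+q=k\}$. This measure is zero. Since $T(1)=\av{|z|^4}$, we obtain \eqref{wick}.
\end{proof}

For nontrivial $P$ we use the normalized moments
\[
r:=\|v\|,\qquad S:=\frac{\av{v^3}}{r^3},\qquad K:=\frac{\av{v^4}}{r^4},\qquad\sigma:=\frac{\|\Pi(S^2)v^2\|^2}{r^4}.
\]
Then $S^2\le\sigma$ by the Cauchy-Schwarz inequality, and
\begin{equation}\label{rSK}
F^0[P]=-\frac\tau2r^2-\frac S3r^3+\frac K4r^4 .
\end{equation}

\begin{lem}\label{l:count}
Let $\rho$ be purely atomic, and put $\nu_j:=r^{-4}\rho\otimes\rho\{|p+q|^2=j\}$. Then
\begin{equation}\label{nus}
2\nu_0+2\nu_1+\nu_2\le1,\qquad\tfrac32\nu_1+\nu_2\le\tfrac23,\qquad\nu_1\le\tfrac13 .
\end{equation}
If the atoms lie on a great circle, then $K=3-3\nu_0$ and $\sigma=2\nu_1$. If $P$ is unfrustrated, there are $m\in[0,2\nu_2]$ and $m'\ge0$ such that
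\begin{equation}\label{unfr}
K\ge3-3\nu_0+3m+3m',\qquad\sigma=2\nu_1+2m+m' .
\end{equation}
\end{lem}

\begin{proof}
We may assume $r=1$. Since $\rho$ is even, $\nu_j=\nu_{4-j}$, which gives the first inequality. The matrix $\int p\otimes p\,d\rho$ has trace one. Hence $\iint(p\cdot q)^2d\rho\,d\rho\ge\frac13$, which gives the second.

For the third, join two lines through the origin by an edge if they make an angle of $60^\circ$. This graph has no clique of size four. Indeed, the Gram matrix of four such lines would be $\frac12(2I+M)$, where $M$ has zero diagonal and off-diagonal entries $\pm1$. The determinant of $2I+M$ is odd, so four vectors in $\R^3$ would be independent. The Motzkin-Straus theorem \cite{MoS} now gives $2\nu_1\le1-\frac13$.

Next, $\widehat{v^2}(k)=\sum_{p+q=k}\hat v(p)\hat v(q)$. By Parseval's identity, $K$ is the sum of $\hat v(p_1)\cdots\hat v(p_4)$ over the quadruples with $p_1+\dots+p_4=0$. In both cases of the lemma this sum converges absolutely. The numbers $s_j=|p_1+p_{j+1}|^2$, $j=1,2,3$, add up to $4$, and $\sigma$ is the part of the sum with $s_1=1$. By inclusion and exclusion, the degenerate quadruples, those with $s_1s_2s_3=0$, contribute $3-3\nu_0$ to $K$ and $2\nu_1$ to $\sigma$. On a great circle there are no others.

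In the unfrustrated case let $m$ be the contribution of $(s_1,s_2,s_3)=(1,1,2)$, and let $m'$ be that of the nondegenerate quadruples with $s_1=1$ and $s_2,s_3\ne1$. Permuting the $p_j$ permutes the $s_j$, so \eqref{unfr} follows. In a quadruple of type $(1,1,2)$, each of the orthogonal pairs $(p_1,p_4)$ and $(p_2,p_3)$ leaves at most two choices for the other. Bounding each term by $\frac12|\hat v(p_1)\hat v(p_4)|^2+\frac12|\hat v(p_2)\hat v(p_3)|^2$ gives $m\le2\nu_2$.
\end{proof}

\section{Proof of Theorem \ref{t:lim}}\label{s:lim}

\Step{Step 1: Lower bound.}
We have $w(t)\ge\frac18t^4-C$ and $|k|^2\le(|k|-|k|^{-1})^2+2$. So the averages of $v_\delta^4$, $|\nabla v_\delta|^2$ and $\delta^{-2}|\Lambda v_\delta|^2$ over $\mathbb T_L$ are bounded. By Rellich's theorem the measures $P_{v_\delta}$ are tight, and a subsequence converges to a translation invariant $P$. For $\varphi\in C_c^\infty(\R^3)$, Parseval's identity gives
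\[
\int\Big|\int_{\R^3}v\,(\Delta+1)\varphi\,dx\Big|^2dP_{v_\delta}(v)\le\frac{C_\varphi}{L^3}\int_{\mathbb T_L}|\Lambda v_\delta|^2dx\to0 .
\]
Thus $P$ is concentrated on solutions of the Helmholtz equation. By Fatou's lemma, $v\mapsto\int_{B_1}w(v)\,dx$ is lower semicontinuous on $L^2_{\rm loc}$, and it is bounded below. Therefore $\liminf F^\delta[v_\delta]\ge\av{w(v)}$, and in particular $\av{v^4}<\infty$.

\Step{Step 2: Upper bound.}
All derivatives of $v$ have finite fourth moments. By the pointwise ergodic theorem we can fix a realization $v$ whose empirical measures over the centered cubes $Q_L$ of side $L$ converge to $P$. We can also arrange that the averages over $Q_L$ of $w(v)$ and of $|\nabla^jv|^4$, $j\le2$, converge to their expectations.

For small $\theta>0$ take $\zeta\in C_c^\infty(Q_L)$ equal to $1$ on $Q_{(1-\theta)L}$, with $|\nabla^j\zeta|\le C(\theta L)^{-j}$. Let $v_\delta$ be the periodic extension of $-\Delta(\zeta v)$. It has zero mean and equals $v$ on $Q_{(1-\theta)L}$. Moreover,
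\[
\frac1{L^3}\int_{\mathbb T_L}|\Lambda v_\delta|^2dx=\frac1{L^3}\int_{Q_L}|\nabla(\Delta+1)(\zeta v)|^2dx\le\frac C{(\theta L)^2}.
\]
The boundary layer contributes $O(\theta)+o(1)$ to the average of $w(v_\delta)$. Since $\delta L\to\infty$, we obtain $F^\delta[v_\delta]=F^0[P]+O(\theta)+o(1)$. Letting $\theta\to0$ slowly with $\delta$ completes the proof. \hfill$\Box$

\section{Proof of Theorem \ref{t:cub}}\label{s:cub}

We prove a stronger form of the second assertion, which will be needed later. The first assertion is obtained at the end of Step 2.

\begin{prop}\label{p:res}
Let $P\in\mathcal P$ be ergodic, and let $c\in L^4(P)$ have spectrum in $S^2$ and an atomless spectral measure. Let $\omega$ be a unimodular eigenfunction whose frequency $k$ has length $0$ or $1$. Then $\av{\bar\omega c^3}=0$.
\end{prop}

\Step{Step 1: Localization.}
If $|k|=1$, we may assume $k\notin\spec c$. Indeed, by (S2), $c-\varphi((D-k)/t)c\to c$ in $L^4$, where $\varphi$ is a cutoff equal to $1$ near the origin.

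Consider a solution of $p_1+p_2+p_3=k$ with $p_j\in S^2\setminus\{k\}$. Put $\lambda_1=p_2\cdot p_3$, $\lambda_2=p_1\cdot p_3$ and $\lambda_3=p_1\cdot p_2$. We claim that after a permutation of the $p_j$,
\begin{equation}\label{nond}
|\lambda_3|<1,\qquad\lambda_1\ne\lambda_2\lambda_3,\qquad\lambda_2\ne\lambda_1\lambda_3 .
\end{equation}
For $k=0$ all $\lambda_j$ equal $-\frac12$, and the claim is clear. For $|k|=1$ we have $\lambda_1+\lambda_2+\lambda_3=-1$. Here $\lambda_3=-1$ would give $p_3=k$, and $\lambda_3=1$ would give $p_1=k$. By symmetry all $|\lambda_j|<1$. If both $\lambda_1=\lambda_2\lambda_3$ and $\lambda_2=\lambda_1\lambda_3$ held, then $\lambda_1=\lambda_2=0$ and $\lambda_3=-1$, which is excluded. So at most one of the three relations of this type holds, and the claim follows.

If $N_1,N_2$ are sufficiently small closed caps centered at $p_1,p_2$, then $N_1+N_2\subset\{0<|\zeta|<2\}$, and there is $c_0>0$ with the following property.

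\begin{itemize}
\item[(T)] Suppose that $0<|\xi|\le\operatorname{diam}N_1$ and that the arcs $N_1\cap C_\xi$ and $N_2\cap C_{-\xi}$ are both nonempty. Then, on $N_1\times N_2$, the derivatives of $|p+q-k|^2$ in $p$ along the first arc and in $q$ along the second have modulus at least $c_0$.
\end{itemize}

To see this, note that $\xi/|\xi|$ is nearly orthogonal to both $p_1$ and $p_2$. Hence the two arcs are nearly parallel to $p_2-\lambda_3p_1$ and to $p_1-\lambda_3p_2$, respectively. The gradient $2(p+q-k)$ is close to $-2p_3$. So the two derivatives are close to nonzero multiples of $\lambda_1-\lambda_2\lambda_3$ and $\lambda_2-\lambda_1\lambda_3$, which do not vanish by \eqref{nond}.

The solutions in $(\spec c)^3$ form a compact set. Decompose $c$ by a sufficiently fine smooth partition of unity in frequency. By (S1), triples of pieces whose spectra contain no solution do not contribute. Thus $\av{\bar\omega c^3}$ is a finite sum of terms
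\[
\av{\bar\omega fgh}=(fg,H),\qquad H:=\omega\bar h,
\]
where $f,g,h$ are pieces of $c$, and $\spec f\subset N_1$, $\spec g\subset N_2$ for a pair of caps satisfying (T). The measure $\rho_H$ has no atoms and is supported in the sphere $\Sigma:=\{|\zeta-k|=1\}$.

\Step{Step 2: A bilinear estimate.}
Let $f_i\in L^4$ be finitely many fields with pairwise disjoint spectra in $N_1$, and let $g_j\in L^4$ be finitely many fields with pairwise disjoint spectra in $N_2$. Atoms are allowed for the moment. We claim that
\begin{equation}\label{bil}
\sum_{i,j}\|\Pi(\Sigma)(f_ig_j)\|^2\le C\Big(\sum_i\|f_i\|^4\Big)^{1/2}\Big(\sum_j\|g_j\|^4\Big)^{1/2}+\sum_{i,j}\rho_{f_i}\otimes\rho_{g_j}\{p+q\in\Sigma\},
\end{equation}
with $C$ depending only on the caps.

Decompose at scale $t$ as in Lemma \ref{l:sq}, and write $\alpha\sim\beta$ if $\dist(t\alpha+t\beta,\Sigma)\le4t$. For all other pairs $\Pi(\Sigma)(f_i^\alpha g_j^\beta)=0$. So the left-hand side of \eqref{bil} is at most
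\begin{equation}\label{cross}
\sum_{i,j}\Big\|\sum_{\alpha\sim\beta}f_i^\alpha g_j^\beta\Big\|^2=\sum_{\alpha\sim\beta}\ \sum_{\alpha'\sim\beta'}(X_{\alpha\alpha'},Y_{\beta\beta'}),
\end{equation}
where
\[
X_{\alpha\alpha'}:=\sum_if_i^\alpha\overline{f_i^{\alpha'}},\qquad Y_{\beta\beta'}:=\sum_j\overline{g_j^\beta}\,g_j^{\beta'} .
\]
We write each inner product as the integral of the complex measure $(\Pi(d\xi)X_{\alpha\alpha'},Y_{\beta\beta'})$, and treat $\xi=0$ and $\xi\ne0$ separately.

By ergodicity, the contribution of $\xi=0$ is
\[
\sum_{\alpha\sim\beta}\sum_{\alpha'\sim\beta'}\av{X_{\alpha\alpha'}}\overline{\av{Y_{\beta\beta'}}}=\sum_{i,j}\iint\Big(\sum_{\alpha\sim\beta}\chi_\alpha(p)\chi_\beta(q)\Big)^2d\rho_{f_i}(p)\,d\rho_{g_j}(q).
\]
The integrand is at most $1$ and vanishes if $\dist(p+q,\Sigma)>8t$. As $t\to0$, this contribution is therefore bounded by the last term of \eqref{bil}.

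Now let $\xi\ne0$ belong to the spectra of both $X_{\alpha\alpha'}$ and $Y_{\beta\beta'}$, with $\alpha\sim\beta$. By (S1) there are $p\in N_1\cap C_\xi$ and $q\in N_2\cap C_{-\xi}$, with $p-\xi\in N_1$, such that the points $p$, $p-\xi$, $q$, $q+\xi$ lie within $2t$ of $t\alpha$, $t\alpha'$, $t\beta$, $t\beta'$, respectively. In particular $|p+q-k|^2=1+O(t)$. By (T), once $\xi$ and $(\alpha,\alpha')$ are given, $q$ is confined to an arc of length $O(t)$. This leaves a bounded number of pairs $(\beta,\beta')$, uniformly in $\xi$ and $t$. The same is true with the roles exchanged.

With respect to a common dominating measure, the density of $(\Pi(d\xi)X,Y)$ is bounded in modulus by the geometric mean of the densities of $\rho_X$ and $\rho_Y$. We apply the Cauchy-Schwarz inequality, first to the sum for fixed $\xi$ and then to the integral. The contribution of $\xi\ne0$ to \eqref{cross} is at most
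\[
C\Big(\sum_{\alpha,\alpha'}\|X_{\alpha\alpha'}\|^2\Big)^{1/2}\Big(\sum_{\beta,\beta'}\|Y_{\beta\beta'}\|^2\Big)^{1/2}.
\]
For small $t$, each $\alpha$ has $f_i^\alpha\ne0$ for at most one $i$. Hence
\[
\sum_{\alpha,\alpha'}\|X_{\alpha\alpha'}\|^2=\sum_i\Big\langle\Big(\sum_\alpha|f_i^\alpha|^2\Big)^2\Big\rangle,
\]
and likewise for $Y$. Lemma \ref{l:sq} now gives \eqref{bil}.

For a single pair of fields, \eqref{bil} implies
\begin{equation}\label{bil1}
\|\Pi(\Sigma)(fg)\|\le C\|f\|\,\|g\| .
\end{equation}
When $k=0$, the partition of unity in Step 1 can be chosen once for the whole sphere, and it applies to any field. Thus \eqref{bil1} proves $|\av{v^3}|\le C_0\|v\|^3$.

If the spectral measures have no atoms, the last term of \eqref{bil} vanishes. Indeed, for fixed $q\ne k$ the condition $p+q\in\Sigma$ means $p\in C_{k-q}$. An atomless finite measure charges only countably many of these circles, and the corresponding points $q$ form a null set.

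\Step{Step 3: Polynomial partitioning.}
We use the following result \cite[Theorem 4.1]{GK}. For every finite Borel measure $\mu$ on $\R^2$ and every integer $d\ge1$, there is a nonzero polynomial of degree at most $d$ such that the complement of its zero set $Z$ is a finite disjoint union of open sets, each of measure at most $Cd^{-2}\mu(\R^2)$. The statement in \cite{GK} is for finite sets. Its proof iterates the polynomial ham sandwich theorem and applies to any finite measure: in each bisection one mollifies the measures and passes to a limit of normalized polynomials.

Return to $f,g,H$ from Step 1, and allow constants to depend on them. Apply the result to the stereographic image of $\rho_f$, and split $Z$ into finitely many Borel sets of measure at most $d^{-2}$. This is possible because $\rho_f$ has no atoms. A circle or line not contained in $Z$ meets it in at most $2d$ points, and $Z$ contains only finitely many circles and lines. We thus obtain a finite Borel partition $(A_i)$ of $S^2$ with $\rho_f(A_i)\le Cd^{-2}$, which has the following property. Every circle, with finitely many exceptions, splits into at most $Cd$ arcs and points, each contained in a single $A_i$. Let $(B_j)$ be such a partition for $\rho_g$.

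If $\zeta=p+q$ with $p,q\in S^2$, then $p\in C_\zeta$, and $p\mapsto\zeta-p$ is a half turn of this circle. The common refinement of the two splittings of $C_\zeta$ has at most $Cd$ pieces. Hence every $\zeta\in N_1+N_2$, with finitely many exceptions, belongs to at most $Cd$ of the sets $A_i+B_j$.

Given $\eta>0$, choose compact sets $A_i'\subset A_i\cap N_1$ and $B_j'\subset B_j\cap N_2$ that omit a total mass at most $\eta$ of $\rho_f$ and of $\rho_g$. Since $\rho_H$ has no atoms, we have
\begin{equation}\label{part}
\sum_i\rho_f(A_i')^2+\sum_j\rho_g(B_j')^2\le\frac C{d^2},\qquad\sum_{i,j}\rho_H(A_i'+B_j')\le Cd .
\end{equation}
Let $f_i=m_i(D)f$, where $0\le m_i\le1$ is smooth, equals $1$ on $A_i'$, and is supported in a small neighborhood of $A_i'$. We take these neighborhoods to be disjoint. Define $g_j$ in the same way. By \eqref{bil1}, replacing $f$ and $g$ by $\sum f_i$ and $\sum g_j$ changes $(fg,H)$ by at most $C\sqrt\eta$. Therefore
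\[
|(fg,H)|\le C\sqrt\eta+\Big(\sum_{i,j}\|\Pi(\Sigma)(f_ig_j)\|^2\Big)^{1/2}\Big(\sum_{i,j}\rho_H(\spec f_i+\spec g_j)\Big)^{1/2}.
\]
Apply \eqref{bil}, whose last term is zero, and shrink the neighborhoods to the compact sets. By \eqref{part},
\[
|(fg,H)|\le C\sqrt\eta+C\,(d^{-2}\cdot d)^{1/2}.
\]
Letting $\eta\to0$ and $d\to\infty$ gives $(fg,H)=0$. This proves Proposition \ref{p:res}, and with it Theorem \ref{t:cub}. \hfill$\Box$

\section{Proof of Theorem \ref{t:main}}\label{s:main}

\Step{Step 1: The threshold and the existence of Bragg peaks.}
By \eqref{rSK}, some real multiple of a nontrivial ergodic field has negative energy if $\tau>-2S^2/(9K)$. All its nonzero multiples have positive energy if $\tau<-2S^2/(9K)$. So the first assertion holds with
\[
\tau_c:=-\tfrac29\sup S^2/K,
\]
where the supremum is over all nontrivial ergodic $P\in\mathcal P$. We have $S^2/K\le\frac89$ by \eqref{four}. By \eqref{bccm}, the field $v_{\rm bcc}$ has $S^2=\frac43$ and $K=\frac{15}4$. This gives the stated bounds on $\tau_c$.

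Let $P$ be a nontrivial ground state. Since $F_*\le0$, formula \eqref{rSK} gives $-\frac\tau2\le\frac13Sr\le\frac13C_0r$, which proves iii).

Suppose that $\rho$ has no atoms. Then Theorem \ref{t:cub} and Lemma \ref{l:four} give $F^0[P]>-\frac\tau2r^2+\frac38r^4$. The right-hand side is the energy of a randomly translated cosine wave of amplitude $\sqrt2\,r$. This contradicts minimality and proves i).

\Step{Step 2: The energy of the continuous part.}
From now on $\tau\le0$, and $v=a+c$ as in \eqref{dec}. Put $V:=w''(a)=3a^2-2a-\tau$. Taylor's formula reads
\begin{equation}\label{tay}
w(a+c)=w(a)+w'(a)c+\tfrac12Vc^2+(a-\tfrac13)c^3+\tfrac14c^4 .
\end{equation}
We have $\av{w'(a)c}=0$ because $\mathbb E[c\,|\,\mathcal K]=0$. Proposition \ref{p:res} gives $\av{c^3}=0$. It also gives $\av{ac^3}=0$, since $a$ is an $L^4$ limit of finite sums of eigenfunctions with frequencies in $S^2$. Hence
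\begin{equation}\label{split}
F^0[P]=\av{w(a)}+\tfrac12\av{Vc^2}+\tfrac14\av{c^4}.
\end{equation}

Let $V_0:=\av V=3\|a\|^2-\tau\ge0$. If $|k|\notin\{0,1\}$, then by \eqref{circ1}
\begin{equation}\label{off}
|\hat V(k)|=3|\widehat{a^2}(k)|\le\tfrac32\|a\|^2\le\tfrac12V_0 .
\end{equation}
For $k\ne0$ put $\gamma(k):=(|\hat V(k)|-V_0)_+$. This function is even and square summable, and it vanishes off $S^2$. Let $\gamma_1\ge\gamma_2\ge0$ be its two largest values over the pairs $\pm k$. When positive, they are attained at unit vectors $k_1$ and $k_2\ne\pm k_1$. Parseval's identity, \eqref{circ2} and \eqref{four} yield
\begin{align*}
-\av{Vc^2}&\le-V_0\|c\|^2+\sum_{k\ne0}|\hat V(k)|\,|\widehat{c^2}(k)|\le\sum_{k\ne0}\gamma(k)|\widehat{c^2}(k)|\\
&\le2(\gamma_1-\gamma_2)|\widehat{c^2}(k_1)|+\gamma_2\|c\|^2\le\Gamma\av{c^4}^{1/2},
\end{align*}
where
\begin{equation}\label{Gam}
\Gamma:=\tfrac{\sqrt2}3(\gamma_1-\gamma_2)+\sqrt{\tfrac23}\,\gamma_2\le0.472\,\gamma_1+0.346\,\gamma_2 .
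\end{equation}
If $\gamma_1=0$, then \eqref{split} gives $F^0[P]\ge\av{w(a)}+\frac14\av{c^4}$. The law of $a$ belongs to $\mathcal P$, so minimality forces $c=0$. If $\gamma_1>0$, we obtain
\begin{equation}\label{low}
F^0[P]\ge\av{w(a)}-\tfrac14\Gamma^2 .
\end{equation}
We now show that this second case cannot occur.

\Step{Step 3: Replacement by two or three plane waves.}
Let $\Psi$ be a finite sum of eigenfunctions with $\|\Psi\|=1$, and let $q\in\R^3$ satisfy $q+\spec\Psi\subset S^2$. Take $s\ge0$ and an independent phase $\vartheta$, uniform on the circle. The field
\[
a(x)+2s\operatorname{Re}\big(e^{i(\vartheta+q\cdot x)}\Psi(x)\big)
\]
is stationary and solves the Helmholtz equation, so its law is in $\mathcal P$. Averaging over $\vartheta$ in the analog of \eqref{tay} removes the odd terms. The energy of this field is thus
\[
\av{w(a)}+s^2\av{V|\Psi|^2}+\tfrac32s^4\av{|\Psi|^4}.
\]
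If $\av{V|\Psi|^2}<0$, the minimum over $s$ equals
\[
\av{w(a)}-\tfrac14\Gamma(\Psi)^2,\qquad\Gamma(\Psi):=\frac{-\av{V|\Psi|^2}}{\big(\frac32\av{|\Psi|^4}\big)^{1/2}} .
\]
By \eqref{low}, it is enough to find $\Psi$ with $\Gamma(\Psi)>\Gamma$. For $\gamma_j>0$ let $\omega_j:=-\overline{\hat V(k_j)}/|\hat V(k_j)|$. This is a unimodular eigenfunction with frequency $-k_j$, and $\av{V\omega_j}=-(V_0+\gamma_j)$.

Suppose first that $\gamma_2\le\frac12\gamma_1$. Take $q\in C_{k_1}$ and $\Psi=(1+\omega_1)/\sqrt2$. Then $\av{V|\Psi|^2}=-\gamma_1$ and $\av{|\Psi|^4}=\frac32$. Hence
\[
\Gamma(\Psi)=\tfrac23\gamma_1>0.645\,\gamma_1\ge\Gamma .
\]

Suppose now that $\gamma_2>\frac12\gamma_1$. Changing the sign of $k_2$ if necessary, we may assume $k_1\cdot k_2\ge-\frac12$ and $k_1\cdot k_2\ne\frac12$. The first condition ensures that there is $q\in C_{k_1}\cap C_{k_2}$. The second ensures that $|k_1-k_2|\ne1$, so \eqref{off} applies to $k_1-k_2$. Take $\Psi=\frac1{\sqrt2}+\frac12\omega_1+\frac12\omega_2$. Then
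\[
|\Psi|^2=1+\tfrac1{\sqrt2}\operatorname{Re}(\omega_1+\omega_2)+\tfrac12\operatorname{Re}(\omega_1\bar\omega_2).
\]
The frequencies $0$, $\pm k_1$, $\pm k_2$, $\pm(k_1-k_2)$ are distinct, so $\av{|\Psi|^4}=\frac{13}8$. Moreover,
\[
\av{V|\Psi|^2}\le V_0-\frac{2V_0+\gamma_1+\gamma_2}{\sqrt2}+\frac{V_0}4\le-\frac{\gamma_1+\gamma_2}{\sqrt2}.
\]
Therefore $\Gamma(\Psi)\ge\sqrt{8/39}\,(\gamma_1+\gamma_2)>0.452\,(\gamma_1+\gamma_2)$. By \eqref{Gam},
\[
\Gamma(\Psi)-\Gamma>0.106\,\gamma_2-0.02\,\gamma_1>0 .
\]
Both cases contradict minimality. Hence $c=0$, and $\rho$ is purely atomic.

\Step{Step 4: The peaks span $\R^3$.}
Since $F^0[P]\le0$ and $\tau\le0$, we have $S>0$. Suppose that the atoms lie on a great circle. Lemma \ref{l:count} gives $S^2\le\sigma=2\nu_1\le\frac23$ and
\[
K=3-3\nu_0\ge\tfrac32+3\nu_1\ge\tfrac32(1+S^2).
\]
The function $(1+y)^3/y^2$ decreases on $(0,2)$. Hence $K^3/S^4\ge(\frac52)^3(\frac32)^2>35$. For $v_{\rm bcc}$ we have instead $S^2=\frac43$ and $K^3/S^4=(\frac{15}4)^3(\frac34)^2<30$.

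Consider the multiple of $v_{\rm bcc}$ that has the same third moment as $v$. Its second moment is smaller, because its value of $S$ is larger. Its fourth moment is strictly smaller, because $\av{v^4}^3=(K^3/S^4)\av{v^3}^4$. As $\tau\le0$, it has lower energy than $P$. This contradiction completes the proof of ii). \hfill$\Box$

\begin{proof}[Proof of Corollary \ref{c:fin}]
Pass to a subsequence with $P_{v_\delta}\rightharpoonup P$. The functional $d_{J,R}$ is continuous on $L^2_{\rm loc}$, and it is uniformly integrable by the bound on fourth moments. So the inner limit equals $\int d_{J,R}\,dP$. Almost every ergodic component $P'$ of $P$ is a ground state, and its diffraction measure is purely atomic by Theorem \ref{t:main}. For every $R$, the integral $\int d_{J,R}\,dP'$ is at most the mass of that measure outside its $J$ heaviest atoms. This mass tends to zero as $J\to\infty$ and is at most $\int v(0)^2dP'$. We conclude by dominated convergence.
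\end{proof}

\section{Proof of Theorem \ref{t:bcc}}\label{s:bcc}

We have $\tau=45A^2-4A$ with $\frac8{99}\le A\le\frac4{45}$. Thus $B:=1/(6A)$ lies in $[\frac{15}8,\frac{33}{16}]$. For a nontrivial unfrustrated state, Lemma \ref{l:count} gives
\begin{align*}
K-B\sigma&\ge3-3\nu_0-2B\nu_1-(4B-6)\nu_2\\
&=3-\tfrac32(2\nu_0+2\nu_1+\nu_2)-(4B-\tfrac{15}2)(\tfrac32\nu_1+\nu_2)-(\tfrac{33}4-4B)\nu_1\\
&\ge\tfrac{15}4-\tfrac43B .
\end{align*}
Inserting this and $\sigma\ge S^2$ in \eqref{rSK}, we obtain
\[
F^0[P]\ge\frac B4r^2(Sr-4A)^2+\frac14\Big(\frac{15}4-\frac43B\Big)\big(r^4-24A^2r^2\big).
\]
The right-hand side has a negative minimum, attained only at $r^2=12A^2$ and $S=2/\sqrt3$. By \eqref{bccm}, the state $Av_{\rm bcc}$ achieves this value.

For any other minimizer, all the inequalities above are equalities. Thus $m=2\nu_2$, $m'=0$, and $2\nu_1+4\nu_2=\sigma=\frac43$. Equality also holds in the first inequality of \eqref{nus} and in at least one of the other two. This forces $\nu_1=\frac13$, $\nu_2=\frac16$ and $\nu_0=\frac1{12}$.

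Equality in the first inequality of \eqref{nus} means that all inner products between atoms lie in $\frac12\Z$. After multiplication by $\sqrt2$, the atoms therefore belong to a simply laced root system of rank at most three. Such a system has at most twelve elements, and twelve only if it is $A_3$. Since $\nu_0=r^{-4}\sum_p\rho(\{p\})^2=\frac1{12}$, the atoms form a rotated copy of $\mathcal R$ and have equal weights.

Finally, $S=2/\sqrt3$ forces each of the $48$ products $\hat v(p_1)\hat v(p_2)\hat v(p_3)$ with $p_1+p_2+p_3=0$ to be positive. Translate a realization so that the coefficients of three simple roots are positive. Every other positive root is obtained by successively adding simple roots, so all coefficients are then positive. Hence the realization is a rotated translate of $Av_{\rm bcc}$. \hfill$\Box$

\end{document}
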